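\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{\textbf{Condensation in a Disordered Nearest-Neighbour Hard-Core Bose-Hubbard Model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Bose-Einstein Condensation (BEC) in the ground state of hard-core bosons with \textit{nearest-neighbour} hopping on $\mathbb Z^d$, $d\ge3$, in a weak random potential near half filling. The result holds for every sufficiently small perturbation of the one-site potential and of the hopping amplitudes. Neither translation invariance nor reflection positivity is required of the perturbed model. We also show that the connected one-particle density matrix decays, on average, with the spin-wave exponent. For a symmetric Bernoulli potential we obtain a transition at half filling: BEC is present for small amplitude and absent for large amplitude. The main tool is a \textit{local} form of Gaussian domination, which the Lee-Yang theorem allows us to transfer from the clean torus into a disordered environment.
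\end{abstract}

\section{Introduction}

The basic question about interacting bosons in a random potential is whether the condensate survives. The physical theory of Ma, Halperin and Lee \cite{MHL} and of Fisher et al.\ \cite{FWGF} predicts that in dimensions $d\ge2$ the superfluid ground state withstands weak disorder, while strong disorder can turn it into an insulator.

Dorlas, Pastur and Zagrebnov \cite{DPZ} established such a picture for \textit{infinite-range} hopping, extending the exact solution of \cite{BD}. For hard-core bosons at half filling in a symmetric Bernoulli potential, they found that BEC disappears when the amplitude of the potential reaches a critical value. Their paper ends with the problem of treating short-range hopping.

For nearest-neighbour hopping, BEC of the clean half-filled hard-core gas was proved by Dyson, Lieb and Simon \cite{DLS} for $d\ge3$, and by Kennedy, Lieb and Shastry \cite{KLS} in the ground state for $d\ge2$. A staggered potential was included in \cite{ALSSY}. These proofs use \textit{reflection positivity}, which is lost in a random potential, however weak. Rigorous results with disorder concern the perfect gas \cite{LPZ}, interactions that weaken as the particle number grows \cite{BKPS}, or the absence of BEC in one dimension \cite{SW}. Recent preprints prove order without reflection positivity in two homogeneous systems, the dilute hard-sphere gas \cite{O1} and the Heisenberg ferromagnet \cite{O2}. The first relies on diluteness and the second on the exchange-loop representation. We know of no earlier proof of BEC for a dense, strongly repulsive lattice gas with nearest-neighbour hopping in a random potential.

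We give such a proof for the hard-core ground state in $d\ge3$. Besides the Gaussian domination of \cite{DLS}, it uses the quantum Lee-Yang theorem \cite{A,SF}, in the language of stable polynomials \cite{BB,W}, and the standard comparison of Dirichlet forms along paths. Stable polynomials, finite-energy flows and a self-improving estimate also appear, in a different arrangement, in \cite{O2}. For other recent uses of the Lee-Yang property of quantum spin systems see \cite{WBGL,RT}.

The paper is organized as follows. Section 2 defines the model, states the main theorem and outlines its proof. Section 3 collects consequences of the Lee-Yang theorem. In Section 4 we prove the local Gaussian domination bound. In Section 5 we compare the fluctuations of the phase in distant regions. The proof of the main theorem is completed in Section 6. Section 7 applies it to random potentials, and Section 8 lists what remains open.

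\section{Model and Main Theorem}

Let $d\ge3$ and let $\Lambda=(\mathbb Z/N\mathbb Z)^d$, where $N$ is a power of $2$. A \textit{configuration} is a set $S\subset\Lambda$ of occupied sites, and vectors of the hard-core Fock space are functions of $S$. The annihilation operator acts by $(a_x\phi)(S)=\phi(S+x)$ if $x\notin S$, and gives $0$ otherwise. Put $n_x=a_x^*a_x$. Our Hamiltonian is
\begin{equation}\label{H}
H=-\sum_{\{x,y\}}t_{xy}\,(a_x^*a_y+a_y^*a_x)+\sum_x v_xn_x-h\sum_x(a_x+a_x^*),
\end{equation}
where the first sum runs over nearest-neighbour bonds. The potential $v_x$ includes the chemical potential, so $v=0$ corresponds to half filling. The last term is the usual \textit{source} breaking the gauge symmetry. Except in Section 7, we assume
\begin{equation}\label{small}
|v_x|\le s,\qquad |t_{xy}-1|\le s,\qquad s\le\tfrac12,\qquad 0<h\le1 .
\end{equation}
By the Perron-Frobenius theorem, $H$ has a unique normalized ground state $\psi>0$. We write $\langle\cdot\rangle$ for the expectation in $\psi$, and $E(K)$ for the lowest eigenvalue of an operator $K$. An \textit{$L$-cube} is a dyadic cube of side $L$.

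\begin{theorem}\label{main}
There are $s>0$, $c_*>0$ and $L_*<\infty$, depending only on $d$, such that the following holds for all $v$ and $t$ satisfying \eqref{small}, all $N$, and all $h$ with $64N^{-2}\le h\le L_*^{-2}$.
\begin{itemize}
\item[(i)] For every $L$-cube $B$ with $L\ge L_*$,
\[
\frac1{|B|}\sum_{x\in B}\langle a_x\rangle\ge\frac1{16}.
\]
In particular, the zero-mode density $|\Lambda|^{-2}\sum_{x,y}\langle a_x^*a_y\rangle$ is at least $1/256$.
\item[(ii)] For all $x,y\in\Lambda$ we have $\langle a_x\rangle\ge c_*$ and $\langle a_x^*a_y\rangle\ge c_*^2$.
\item[(iii)] For every $\epsilon>0$ there is $C_\epsilon=C_\epsilon(d)$ such that, for every $L$-cube $B$,
\[
0\le\frac1{|B|^2}\sum_{x,y\in B}\big(\langle a_x^*a_y\rangle-\langle a_x\rangle\langle a_y\rangle\big)\le C_\epsilon L^{1-d+\epsilon}.
\]
\end{itemize}
\end{theorem}

The bounds are uniform as $N\to\infty$ and then $h\to0$, so they express BEC in the sense of Bogoliubov's quasi-averages. The exponent $1-d$ in (iii) is the one predicted by spin-wave theory.

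We use the Pauli matrices $X_x=a_x+a_x^*$ and $Y_x=i(a_x-a_x^*)$. The hopping term of a bond is then $-\frac12t_{xy}(X_xX_y+Y_xY_y)$. For a function $f$ we write $X(f)=\sum_xf_xX_x$, and similarly $Y(f)$, $a(f)$, $a^*(f)$. For real $f$ put
\[
m(f)=\langle X(f)\rangle,\qquad \sigma(f)=\|Y(f)\psi\| .
\]
Thus $\sigma$ is a seminorm which measures the fluctuation of the phase. The uniform probability vector on a set $A$ is denoted by $\chi_A$, and $m_x=\langle X_x\rangle\in[0,1]$. The measure $\psi(S)^2$ on configurations is $\sP$, with expectation $\sE$.

The constants $C,c>0$ depend only on $d$. The symbols $o(1)$ and $L^{-\infty}$ refer to $L\to\infty$, uniformly in all other parameters; the second denotes decay faster than every power. We write $3B$ for the cube concentric with $B$ and three times as large.

\medskip
\noindent\textit{Outline of the proof.} We show that $\sigma$ is small on all large cubes, by lowering $h$ continuously. If $\sigma$ is small on a cube of side about $(\log L)^{3/4}$, then a particle can be inserted there at a moderate cost, except with probability $L^{-\infty}$. Chains of such cubes carry the phase over distances of order $L$, and this gives an improved bound at the scale $L$. The argument closes at all scales above some threshold. Below the threshold the perturbation is negligible \textit{inside} a cube, but the state outside is unknown. It could a priori contain insulating walls which cross the cube. Gaussian domination with the trivial boundary error $O(L^{d-1})$ does not exclude such walls. We reduce the error to order $L^{d-2}$, up to logarithms, which does.

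\section{Consequences of the Lee-Yang Theorem}

A polynomial is \textit{stable} if it has no zero when all its variables have positive imaginary parts. We use the following facts \cite{BB,COSW,W}.
\begin{itemize}
\item[(S1)] Each of these operations turns a stable polynomial into a stable polynomial or zero: positive rescaling or identification of variables, setting a variable equal to a real number, applying $\partial_i+\partial_j$, and taking limits.
\item[(S2)] If $g$ is stable, then $\im\partial_j\log g\le0$ on the product of upper half-planes. If $g$ is also real, then $\partial_i\partial_j\log g\le0$ at real points where $g\ne0$.
\item[(S3)] An invertible linear operator $T$ on multi-affine polynomials preserves stability if its symbol $T[\prod_x(z_x+w_x)]$ is stable in $(z,w)$.
\item[(S4)] A quadratic form with non-negative coefficients and exactly one positive eigenvalue is stable.
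\end{itemize}
We also use the Schwarz-Pick lemma in the following form. If $G$ is analytic in the strip $|\im\xi|<\kappa$ and $\im G\le0$ there, then
\begin{equation}\label{pick}
|G'(\xi)|\le 2\kappa^{-1}|\im G(\xi)|,\qquad \xi\in\mathbb R .
\end{equation}

The next lemma is a version of the theorem of Asano, Suzuki and Fisher \cite{A,SF}.

\begin{lemma}\label{LY}
Let $K$ be a finite product of operators of the forms $e^{\tau(a_x^*a_y+a_y^*a_x)}$ with $\tau\ge0$, $e^{\tau n_x}$ with $\tau\in\mathbb R$, $1+q_ja_x$, and $1+p_ja_x^*$. Then $\Tr K$ is a real stable polynomial in the variables $(q_j,-p_j)$.
\end{lemma}

\begin{proof}
Identify a vector $\phi$ with the polynomial $g(z)=\sum_S\phi(S)\prod_{x\in S}z_x$. The last three types of operators act in the variable $z_x$ by
\[
g(z_x)\mapsto g(e^\tau z_x),\qquad g(z_x)\mapsto g(z_x+q_j),\qquad g(z_x)\mapsto(1+p_jz_x)\,g\Big(\frac{z_x}{1+p_jz_x}\Big).
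\]
They preserve stability when $\im q_j>0>\im p_j$. The first type has the symbol
\[
z_xz_y+w_xw_y+(z_xw_y+z_yw_x)\cosh\tau+(z_xw_x+z_yw_y)\sinh\tau .
\]
Its eigenvalues are proportional to $1+e^\tau$, $1-e^\tau$, $e^{-\tau}-1$ and $-e^{-\tau}-1$. So it preserves stability by (S3) and (S4). Hence $K[\prod_x(z_x+w_x)]$ is stable in $(z,w,q,-p)$. Applying $\prod_x(\partial_{z_x}+\partial_{w_x})$ and setting $z=w=0$ gives $\Tr K$. This is not the zero polynomial, since it is positive at $p=q=0$. Now use (S1).
\end{proof}

Let $H_0$ be of the form \eqref{H} with $h=0$, and put
\[
\mathcal Z(p,q)=\Tr\exp\{-\beta(H_0-a^*(p)-a(q))\}.
\]
By the Trotter formula and Hurwitz's theorem, $\mathcal Z\ne0$ when $\im q_x>0>\im p_x$ for all $x$. This remains true when $p_x=q_x$ is fixed and real at some of the sites, because $\mathcal Z>0$ for $p=\bar q$. On these sets (S2) gives
\begin{equation}\label{herglotz}
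\im\partial_{q_x}\log\mathcal Z\le0\qquad\text{for every }x .
\end{equation}

We may also insert further factors into the trace, including the projection onto a configuration $S$, and let $\beta\to\infty$. It follows that
\begin{equation}\label{stab}
\langle e^{a^*(p)}e^{a(q)}\rangle\ \text{ is stable in }(q,-p),\qquad (e^{a(q)}\psi)(S)\ \text{ is stable in }q .
\end{equation}
By (S2), the first statement yields
\begin{equation}\label{ray}
\langle a_xa_y\rangle\le\langle a_x\rangle\langle a_y\rangle\le\langle a_x^*a_y\rangle .
\end{equation}
Therefore, for $x\ne y$,
\begin{equation}\label{XY}
\langle Y_xY_y\rangle\ge0,\qquad \langle X_xX_y\rangle\le\langle Y_xY_y\rangle+m_xm_y .
\end{equation}
In particular, $\sigma$ is \textit{monotone}:
\begin{equation}\label{mono}
\|f\|_2\le\sigma(f)\le\sigma(f')\le\|f'\|_1\qquad\text{if }0\le f\le f' .
\end{equation}

Let $R_x=a_x\psi/\psi$ be the \textit{insertion ratio}. For a probability vector $f$ define
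\[
F=\frac{a(f)\psi}{\psi}=\sum_xf_xR_x,\qquad w_x(S)=\big(F(S)-F(S+x)\big)\one_{x\notin S}.
\]
The second statement of \eqref{stab} and (S2) show that $R_y(S+x)\le R_y(S)$. Hence
\begin{equation}\label{wpos}
0\le w_x\le F,\qquad \sE F^2\le1 .
\end{equation}
For $g\ge0$ put
\[
\Gamma(g,f)=\sE\sum_xg_xR_xw_x=\langle a^*(g)a(f)\rangle-\langle a(g)a(f)\rangle .
\]
Since $\langle Y(g)Y(f)\rangle=2\Gamma(g,f)+\sum_xg_xf_x\langle1-2n_x\rangle$, we get from \eqref{mono}
\begin{equation}\label{Gam}
\Gamma(g,f)\le\sigma(g)\sigma(f),\qquad \sigma(f)^2\le2\Gamma(f,f)+\|f\|_2^2 .
\end{equation}

The ground-state representation of $H$ gives
\begin{align}
\mathcal D(F)&:=\sum_{\{S,S'\}}|H_{SS'}|\,\psi(S)\psi(S')\big(F(S)-F(S')\big)^2\notag\\
&=\langle a^*(f)(H-E(H))a(f)\rangle\le\langle[a^*(f),[H,a(f)]]\rangle\le C\|f\|_2^2 .\label{Dir}
\end{align}
The source contributes $h\,\sE\sum_xR_xw_x^2$ to $\mathcal D(F)$. By the Cauchy-Schwarz inequality and \eqref{Gam},
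\begin{equation}\label{field}
\sigma(f)^2\le Ch^{-1/2}\|f\|_2^2 .
\end{equation}

The last consequence of stability turns a bound on the variance into an exponential bound.

\begin{lemma}\label{tail}
If $f$ is a probability vector with $m(f)\ge1/10$, then
\[
\sP\big(a(f)\psi\le c\,\psi\big)\le e^{-c/\sigma(f)^2}.
\]
The same holds with $a^*(f)$ in place of $a(f)$.
\end{lemma}

\begin{proof}
Write $m=m(f)$ and $\sigma=\sigma(f)$. We first prove an inequality of Sz\'asz type, cf.\ \cite{K}:
\begin{equation}\label{szasz}
\|e^{-\lambda a(f)}\psi\|^2\le\exp(-\lambda m+C\lambda^2\sigma^2),\qquad\lambda>0 .
\end{equation}
The polynomial $g(z_1,z_2)=\langle e^{-z_2a^*(f)}e^{z_1a(f)}\rangle$ is real and stable, and $g(0)=1$. Let $\phi_j=\partial_j\log g$, so that $\phi_1(0)=-\phi_2(0)=m/2$. The rational function $\phi_j(t,t)$ is real on the real axis and has non-positive imaginary part above it. The derivatives of these two functions at $t=0$ are non-positive, and their sum is $-2\Gamma(f,f)\ge-2\sigma^2$. The partial fraction expansion therefore gives
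\[
|\phi_j(iy,iy)-\phi_j(0)|\le2y\sigma^2,\qquad y\ge0 .
\]
Next apply \eqref{pick}, with $\kappa=\lambda$, to $t\mapsto\phi_j(i\lambda-t,i\lambda+t)$. Gronwall's lemma shows that $|\phi_j-\phi_j(0)|\le C\lambda\sigma^2$ for $0\le t\le\lambda$. Integrating $d\log g$ along these two segments, we find that $|g(-\lambda+i\lambda,\lambda+i\lambda)|$ is bounded by the right-hand side of \eqref{szasz}. By (S2), $|g(-\lambda+iy,\lambda+iy)|$ increases with $y\ge0$. Its value at $y=0$ is the left-hand side of \eqref{szasz}.

By \eqref{stab}, the polynomial $\lambda\mapsto(e^{\lambda a(f)}\psi)(S)/\psi(S)$ has only real zeros. Its coefficients are non-negative, so it equals $\prod_j(1+\lambda b_j)$ with $b_j\ge0$ and $\sum_jb_j=F(S)$. We have $\int_1^2\log|1-ub|\,du\ge-Cb$ for all $b\ge0$. Jensen's inequality and \eqref{szasz} now give
\[
\sE\,e^{-2C\lambda F}\le\int_1^2\|e^{-u\lambda a(f)}\psi\|^2\,du\le\exp(-\lambda/10+C\lambda^2\sigma^2).
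\]
Take $\lambda$ to be a small multiple of $\sigma^{-2}$ and use Markov's inequality. The statement for $a^*(f)$ follows by the particle-hole transformation $\prod_xX_x$, which replaces $v$ by $-v$.
\end{proof}

\section{Local Gaussian Domination}

\subsection{Transfer from the clean torus}

Let $H^\circ$ be the Hamiltonian with $t=1$, $v=0$, $h=0$ on a torus of even side. Gaussian domination (\cite{DLS}; see also \cite[Lemma 1]{ALSSY}) states that $E(H^\circ-X(f))\ge E(H^\circ)-(f,(-\Delta)^{-1}f)$ whenever $\sum_xf_x=0$. By Thomson's principle it follows that
\begin{equation}\label{GD}
E(H^\circ-X(f))\ge E(H^\circ)-\|\vartheta\|_2^2\qquad\text{if }f=\operatorname{div}\vartheta .
\end{equation}
Here $\vartheta$ is a real flow, and each bond is counted once in $\|\vartheta\|_2^2$.

In this section $B$ is an $L$-cube, where $L$ is large and
\begin{equation}\label{range}
L\le N/8,\qquad s\le L^{-2},\qquad h\le L^{-2}.
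\end{equation}

\begin{proposition}\label{local}
Let $f=\operatorname{div}\vartheta$, where $\vartheta$ is a flow on the bonds of $B$. For all $\kappa\in(0,1]$,
\[
E(H-Y(f))\ge E(H)-\|\vartheta\|_2^2-C\kappa\|f\|_1-C\kappa^{-1}L^{d-2}\log L .
\]
\end{proposition}

\begin{proof}
Obtain $H'$ from $H$ by setting $t=1$, $v=0$, $h=0$ in all terms that meet $3B$. Then $\|H-H'\|\le CL^{d-2}$. Take $H^\circ$ on the torus of side $8L$, which contains a copy of $3B$. Let $K$ be either $H'$ or $H^\circ$. Outside $3B$ it has a source term $-\sum_xh_xX_x$ with $h_x\ge0$. Let $\Sigma$ be the set of sites of $3B$ adjacent to its complement. Denote by $\mathcal F(\xi,\theta)$ the free energy, at inverse temperature $\beta$, of
\begin{equation}\label{Kxi}
K-\theta X(\one_\Sigma)-\xi X(f)-\kappa Y(|f|),\qquad \xi\in\mathbb R,\ \ \theta\ge0 .
\end{equation}
All estimates below are uniform in $\beta$.

\textit{Step 1: rotations are cheap.} Rotate the fields acting in $B$ by an angle $\varphi$ in the $XY$-plane. The resulting free energy $\mathcal F_\varphi$ is $2\pi$-periodic. Choose a function $u$ equal to $1$ on $B$ and to $0$ on $\Sigma$ and outside $3B$, with $|\nabla u|\le2/L$. The gauge transformation $\exp(i\varphi\sum_xu_xn_x)$ moves the dependence on $\varphi$ into hopping phases $e^{i\varphi(u_x-u_y)}$. The second derivative of a free energy is at most the norm of the second derivative of the Hamiltonian. Hence $\partial_\varphi^2\mathcal F_\varphi\le CL^{d-2}$, and periodicity gives
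\begin{equation}\label{torque}
|\partial_\varphi\mathcal F_\varphi|\le CL^{d-2}.
\end{equation}
This holds for arbitrary fields in $B$, in particular also for $\kappa=\theta=0$.

\textit{Step 2: the response of $\Sigma$ is small.} Rotating the fields in $B$ is equivalent to rotating all other fields in the opposite direction. Therefore
\[
|\partial_\varphi\mathcal F_\varphi|_{\varphi=0}=\Big|\theta\langle Y(\one_\Sigma)\rangle_\beta+\sum_xh_x\langle Y_x\rangle_\beta\Big|,
\]
where $\langle\cdot\rangle_\beta$ is the Gibbs state of \eqref{Kxi}. In the notation of \eqref{herglotz}, the fields in $B$ are $q_x=\xi f_x+i\kappa|f_x|$ and $p_x=\xi f_x-i\kappa|f_x|$, and all others are real. Since $a_x=(X_x-iY_x)/2$, we obtain $\langle Y_x\rangle_\beta\ge0$ for all $x$. Thus \eqref{torque} implies
\[
0\le\langle Y(\one_\Sigma)\rangle_\beta\le CL^{d-2}/\theta .
\]
The function $G(\xi)=\langle a(\one_\Sigma)\rangle_\beta=\beta^{-1}\sum_{x\in\Sigma}\partial_{q_x}\log\mathcal Z$ is analytic for $|\im\xi|<\kappa$. By \eqref{herglotz} it satisfies $\im G\le0$ there. For real $\xi$ we have $2\im G=-\langle Y(\one_\Sigma)\rangle_\beta$ and $2\operatorname{Re}G=-\partial_\theta\mathcal F$. So \eqref{pick} gives
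\begin{equation}\label{mixed}
|\partial_\xi\partial_\theta\mathcal F|\le\frac{CL^{d-2}}{\kappa\,\theta}.
\end{equation}
Integrate over $0\le\xi\le1$ and $L^{-1}\le\theta\le L$. For $\theta\le L^{-1}$ use $|\partial_\theta\mathcal F|\le|\Sigma|\le CL^{d-1}$. We find that $\mathcal F(1,\theta)-\mathcal F(0,\theta)$ changes by at most $C\kappa^{-1}L^{d-2}\log L$ between $\theta=0$ and $\theta=L$.

\textit{Step 3: a strong field on $\Sigma$ decouples the interior.} Let $O$ be a self-adjoint operator of norm at most $1$ acting on sites other than $x$. For every $\eta>0$,
\[
\pm(1-X_x)O\le1-X_x,\qquad \pm Y_xO\le\eta^{-1}(1-X_x)+\eta .
\]
Take $\theta=L$. In all hopping terms that meet $\Sigma$, replace $X_x$ by $1$ and $Y_x$ by $0$ for $x\in\Sigma$. With $\eta=C/L$, the operator that is dropped lies between
\[
\pm\Big(L\sum_{x\in\Sigma}(1-X_x)+CL^{d-2}\Big),
\]
and its expectation vanishes if $X_x=1$ on $\Sigma$. Hence the ground state energy of \eqref{Kxi} equals $E_{\rm in}(\xi)+E_{\rm out}+O(L^{d-2})$. Here $E_{\rm out}$ does not depend on $\xi$, and $E_{\rm in}(\xi)$ is the same for $K=H'$ and for $K=H^\circ$.

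Let $\beta\to\infty$, and remove the term $\kappa Y(|f|)$ at a cost $\kappa\|f\|_1$. By Steps 2 and 3, the differences $E(K-X(f))-E(K)$ for the two choices of $K$ agree up to $C\kappa\|f\|_1+C\kappa^{-1}L^{d-2}\log L$. For $K=H^\circ$ use \eqref{GD}. For $K=H'$, Step 1 allows us to replace $X(f)$ by $Y(f)$ at a cost $CL^{d-2}$.
\end{proof}

\subsection{Fluctuations}

To pass from energies to fluctuations, we test Proposition \ref{local} on states obtained from $\psi$ by weak measurements. For a real function $g$ and $\tau\in(0,1]$ define
\[
\Delta_\tau(g)=\mathbb E_\zeta\big\langle e^{i\tau\zeta Y(g)/2}He^{-i\tau\zeta Y(g)/2}-H\big\rangle ,
\]
where $\zeta$ is a standard Gaussian variable. The conjugation rotates the spin at $x$ about the $Y$-axis by the angle $\tau\zeta g_x$. The first-order term averages to zero, so
\begin{equation}\label{Delta}
\Delta_\tau(g)\le C\tau^2\|g\|_2^2 .
\end{equation}

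\begin{lemma}\label{filter}
Let $g_j=\operatorname{div}\vartheta_j$, with $\|g_j\|_1\le2$. Suppose that the flows $\vartheta_j$ are supported in subsets of $B$ at mutual distances at least $2$. For all $b>0$ and $\tau,\kappa\in(0,1]$,
\[
\sum_j\Big[b\tau\,\sigma(g_j)^2-b^2(1+4\tau^2)\|\vartheta_j\|_2^2-\Delta_\tau(g_j)-C\kappa b\Big]\le C\kappa^{-1}L^{d-2}\log L .
\]
\end{lemma}

\begin{proof}
The operators $A_j=Y(g_j)$ commute. For $\xi=(\xi_j)$ put
\[
\psi_\xi=\prod_j(2\pi)^{-1/4}e^{-(\xi_j-\tau A_j)^2/4}\,\psi,\qquad f_\xi=b\sum_j\xi_jg_j .
\]
Under the probability density $\|\psi_\xi\|^2$, the variable $\xi_j$ is distributed as $\tau A_j$ plus an independent standard Gaussian. Hence $\xi_j^2$ has mean at most $1+4\tau^2$, and
\[
\int(\psi_\xi,Y(f_\xi)\psi_\xi)\,d\xi=b\tau\sum_j\sigma(g_j)^2 .
\]
In a joint eigenbasis of the $A_j$, the integral $\int|\psi_\xi)(\psi_\xi|\,d\xi$ is $|\psi)(\psi|$ with its entries multiplied by $\prod_je^{-\tau^2(A_j-A_j')^2/8}$. The same multiplier results from averaging independent conjugations by $e^{i\tau\zeta_jA_j/2}$. Each term of $H$ meets at most one support, so
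\[
\int(\psi_\xi,H\psi_\xi)\,d\xi=E(H)+\sum_j\Delta_\tau(g_j).
\]
Apply Proposition \ref{local} to $f_\xi$ with the trial vector $\psi_\xi$, and integrate over $\xi$.
\end{proof}

Call an $r$-cube $Q\subset B$, $r\le L/2$, \textit{rough} if
\[
\sigma(\chi_Q-\chi_{Q'})>\eta_r:=C_0/r+(\log L)^{-3},
\]
where $Q'$ is either its dyadic parent or an $r$-cube in $B$ sharing a face with it. The constant $C_0=C_0(d)$ is fixed in the next lemma.

\begin{lemma}\label{rough}
The number of rough $r$-cubes in $B$ is at most $C(L/r)^{d-2}(\log L)^{19}$.
\end{lemma}

\begin{proof}
By the Poincar\'e inequality, $g=\chi_Q-\chi_{Q'}$ is the divergence of a flow in $Q\cup Q'$ with $\|\vartheta\|_2^2\le C_1r^{2-d}$. By \eqref{Delta}, $\Delta_1(g)\le C_2r^{-d}$. Among the rough $r$-cubes we can select a proportion $5^{-d}$ for which the sets $Q\cup Q'$ are at mutual distances at least $2$. Let $n$ be their number and put $\eta=\eta_r^2$. We may assume $\eta\le4$, since $\sigma(g)\le2$.

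Apply Lemma \ref{filter} with $\tau=1$, $b=\eta r^{d-2}/(20C_1)$ and $\kappa=c\eta$. We have $\eta\ge C_0^2r^{1-d}$, because $d\ge3$. For $C_0$ large and $c$ small, each of the three negative terms is at most $b\eta/4$. Thus $nb\eta/4\le C\eta^{-1}L^{d-2}\log L$. The claim follows from $\eta\ge(\log L)^{-6}$.
\end{proof}

Suppose that an $r$-cube $Q$ lies in an $\ell$-cube $A$, and that no dyadic cube between them is rough. Summing over the dyadic scales gives
\begin{equation}\label{tele}
\sigma(\chi_Q-\chi_A)\le2C_0/r+2(\log L)^{-2}.
\end{equation}

\subsection{The order parameter}

The next lemma is a local version of the sum rule argument of \cite{DLS}.

\begin{lemma}\label{ampl}
Assume \eqref{range}, with $L$ large enough. Suppose that $G\subset B$ satisfies $|G|\ge\frac{199}{200}|B|$ and $\sigma(\chi_G)^2\le2L^{-3/2}$. Then $m(\chi_B)\ge1/8$.
\end{lemma}

\begin{proof}
Let $\ell$ be the smallest power of $2$ not less than $L^{1-1/(2d)}$. For an $\ell$-cube $A\subset B$, monotonicity \eqref{mono} gives
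\[
\sigma(\chi_A)\le(L/\ell)^d\sigma(\chi_G)+|A\setminus G|/|A| .
\]
The average of the right-hand side over $A$ is at most $1/200+o(1)$. Fix a large power of two $r_0$. By Lemma \ref{rough}, the rough cubes of side at most $\ell$ cover a proportion $o(1)$ of $B$. By \eqref{tele}, the average of $\sigma(\chi_Q)$ over the $r_0$-cubes in $B$ is then at most $1/200+2C_0/r_0+o(1)$.

Let $p_k(x,\cdot)$ be the law of the simple random walk on $\mathbb Z^d$ after $k$ steps. Put $W=\sum_{k\ge0}p_k(0,0)$. This constant decreases with $d$, and $W<1.517$ for $d=3$ \cite{DLS}. For a fixed large $n$ define
\[
\nu_x=\sum_Qp_n(x,Q)\chi_Q,\qquad g_x=\one_x-\nu_x ,
\]
where the sum runs over $r_0$-cubes. We consider only those $x\in B$ whose distance from the complement of $B$ exceeds $n+r_0$, and denote averages over them by a bar. Since $p_n$ is doubly stochastic and $\sigma(g_x)^2\ge1-2\sigma(\nu_x)$,
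\begin{equation}\label{low}
\overline{\sigma(g_x)^2}\ge0.99-4C_0/r_0-o(1).
\end{equation}

The gradient of $(2d)^{-1}\sum_{k<n}p_k(x,\cdot)$ is a flow from $x$ to $p_n(x,\cdot)$ of energy at most $W/(2d)$. Spreading the mass uniformly within each $r_0$-cube requires a further flow of energy at most $Cr_0^2\|p_n(x,\cdot)\|_2^2$. So $g_x=\operatorname{div}\vartheta_x$, where $\|\vartheta_x\|_2^2\le W/(2d)+\epsilon_n$ and $\|\nu_x\|_\infty\le\epsilon_n$, and $\epsilon_n\to0$ as $n\to\infty$.

Let $e_1(x)$ and $e_2(x)$ be the averages of $\langle X_xX_y\rangle$ and $\langle Y_xY_y\rangle$ over the neighbours $y$ of $x$. A rotation of the spin at $x$ by $\tau\zeta$ raises the energy of the bond $\{x,y\}$ by $\frac14\tau^2\langle X_xX_y\rangle$, to leading order. Hence
\[
\Delta_\tau(g_x)=\tau^2\Big(\frac d2\,e_1(x)+O(\tau^2+\epsilon_n+L^{-2})\Big).
\]
Split the points $x$ into finitely many sublattices, on each of which the flows are well separated. Apply Lemma \ref{filter} to each of them with $b=d\tau/W$ and $\kappa=\tau^2$, where $\tau$ is small and fixed. After summation and division by $b\tau$ we get
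\begin{equation}\label{up}
\overline{\sigma(g_x)^2}\le\frac12+\frac W2\,\overline{e_1}+O(\tau+\epsilon_n)+o(1).
\end{equation}
Choose $r_0$, then $n$ and $\tau$, and finally $L$. Then \eqref{low} and \eqref{up} give $W\overline{e_1}\ge0.975$, so $\overline{e_1}\ge0.642$.

The operator $\sum_{y\sim x}(X_xX_y+Y_xY_y)$ couples a spin $1/2$ to a spin of size at most $d$. Its largest eigenvalue is $2\sqrt{d(d+1)}$. Thus $e_1+e_2\le\sqrt{1+1/d}<1.155$. By \eqref{XY}, $m_x\ge e_1-e_2\ge2e_1-1.155$. Therefore $\overline{m_x}\ge0.129$, and the boundary layer changes this average by $o(1)$.
\end{proof}

\section{Transport of the Phase}

For large $L$, let $\rho=\rho(L)$ be the largest power of $2$ not exceeding $(\log L)^{3/4}$. In this section we assume only \eqref{small} and $L\le N$. A \textit{hop} is the move of one particle to an empty neighbouring site.

\begin{lemma}\label{harnack}
There is $M=L^{o(1)}$ with the following property. For every $\rho$-cube $Q$, all configurations $S$ outside a set of $\sP$-measure $L^{-\infty}$ satisfy
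\begin{equation}\label{harn}
\psi(S')\ge\psi(S)/M\quad\text{whenever $S'$ arises from $S$ by at most $3d\rho$ hops in $3Q$.}
\end{equation}
\end{lemma}

\begin{proof}
Put $n_0=\lceil\log L/\sqrt{\log\log L}\,\rceil$ and $\tau=(\log L)^{-d-1}$. Let $D_j$ be the cube obtained by adding $j$ layers to $3Q$. Write $H=H^D-V$, where $-V$ consists of the hopping and source terms that meet $D_{n_0}$. Then $V$ has non-negative entries and $\tau\|V\|\le C/\log L$. The operator $H^D$ has a non-negative ground state, so $H^D\ge E(H)$.

Expand $\psi=e^{-\tau(H-E(H))}\psi=\sum_n\psi_n$ in powers of $V$. We have $\psi_n\ge0$ and $\|\psi_n\|\le(C/\log L)^n$. Hence $\|\sum_{n\ge n_0}\psi_n\|=L^{-\infty}$. By Markov's inequality, outside a set of $\sP$-measure $L^{-\infty}$,
\begin{equation}\label{half}
\sum_{n<n_0}\psi_n(S)\ge\psi(S)/2 .
\end{equation}

In the path expansion of $e^{-\tau H}$ all weights are non-negative. The left-hand side of \eqref{half} collects the paths with fewer than $n_0$ jumps meeting $D_{n_0}$. Each such path avoids the edge boundary of at least one $D_j$, $0\le j<n_0$. Deleting the hopping across that boundary splits $H$ into $H_j^{\rm in}+H_j^{\rm out}$. Let $-V_j$ be the off-diagonal part of $H_j^{\rm in}$. Its diagonal part has norm at most $1/\tau$. Put $\phi_j=e^{-\tau(H_j^{\rm out}-E(H))}\psi\ge0$. Then
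\[
\frac{\psi(S)}2\le e\sum_{j<n_0}\sum_{n<n_0}\frac{\tau^n}{n!}(V_j^n\phi_j)(S)\le e\,2^{n_0}\sum_{j<n_0}(e^{\tau V_j/2}\phi_j)(S).
\]
Now let $S'$ arise from $S$ by $k\le3d\rho$ hops in $3Q$. For every $j$,
\[
\psi(S')\ge e^{-1}(e^{\tau V_j/2}e^{\tau V_j/2}\phi_j)(S')\ge e^{-1}\frac{(\tau/4)^k}{k!}(e^{\tau V_j/2}\phi_j)(S).
\]
This proves \eqref{harn} with $\log M=O(n_0+\rho\log\log L)=o(\log L)$.
\end{proof}

Call a $\rho$-cube $Q$ \textit{anchored} if it supports a probability vector $f$ with
\[
m(f)\ge1/10,\qquad \sigma(f)^2\le2\rho^{-3/2}.
\]
For such a cube, let $\Omega_Q$ be the set of configurations $S$ with the following two properties. Here $c$ is the constant of Lemma \ref{tail}.
\begin{itemize}
\item[(a)] There is an empty site $y_Q\in Q$ such that $\psi(S+y_Q)\ge c\psi(S)$ and $S+y_Q$ satisfies \eqref{harn}.
\item[(b)] There is an occupied site $z\in Q$ such that $\psi(S-z)\ge c\psi(S)$ and $S-z$ satisfies \eqref{harn}.
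\end{itemize}
We claim that
\begin{equation}\label{Omega}
\sP(\Omega_Q^c)=L^{-\infty}.
\end{equation}
By Lemma \ref{tail}, a site $y\in Q$ with $\psi(S+y)\ge c\psi(S)$ exists except with probability $\exp(-c\rho^{3/2}/2)$. This is $L^{-\infty}$, because $\rho^{3/2}$ is of order $(\log L)^{9/8}$. For each $y$, the probability that $\psi(S+y)\ge c\psi(S)$ while $S+y$ violates \eqref{harn} is at most $c^{-2}L^{-\infty}$, by Lemma \ref{harnack}. The argument for (b) is the same.

An extra particle can be moved from $y$ to any other empty site $x$ along a shortest lattice path, with one hop for each bond. To cross a run of occupied sites, we shift the particles of the run forward one at a time, starting with the foremost. Every intermediate configuration then differs from $S$ in at most three sites. The same is true for an extra hole. Replacing $M$ by $M/c$, we conclude that on $\Omega_Q$
\begin{equation}\label{flip}
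\psi(S')\ge\psi(S)/M\quad\text{if $S'$ differs from $S$ at one site of $3Q$.}
\end{equation}
This bound also holds for the intermediate configurations just described.

\begin{proposition}\label{transport}
Let $\gamma=(Q_0,\dots,Q_k)$ be a random self-avoiding path of anchored $\rho$-cubes, in which consecutive cubes share a face. Suppose that all paths lie in a fixed cube of side at most $L^2$. Let $\pi$ be the law of $\gamma$, let $f$ and $f'$ be the $\pi$-averages of $\chi_{Q_0}$ and $\chi_{Q_k}$, and put $J=\sum_Q\pi(Q\in\gamma)^2$. Then
\begin{equation}\label{tr}
\sigma(f)^2\le L^{o(1)}\big(\sigma(f')^2+\sqrt J\,\|f\|_2\big),\qquad\text{and}\qquad\|f\|_2\le\sqrt J .
\end{equation}
\end{proposition}

\begin{proof}
The second inequality is immediate. Let $F$ and $w_x$ be associated with $f$ as in Section 3. For an anchored cube $Q$ define
\[
D_Q(S)=\one_{\Omega_Q}\max_{x\in3Q\setminus S}|w_x-w_{y_Q}| .
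\]
The difference $w_x-w_{y_Q}=F(S+y_Q)-F(S+x)$ is a sum of at most $3d\rho$ increments of $F$ along hops. The configurations involved have $\psi\ge\psi(S)/M$, and each of them arises from at most $C\rho^{3d}$ configurations $S$. Thus $\sE D_Q^2$ is at most $L^{o(1)}$ times the part of $\mathcal D(F)$ due to hops in $3Q$. By \eqref{Dir},
\begin{equation}\label{DQ}
\sum_Q\sE D_Q^2\le L^{o(1)}\|f\|_2^2 .
\end{equation}

Fix $\gamma$ and let $\Omega=\bigcap_i\Omega_{Q_i}$. By \eqref{Omega}, $\sP(\Omega^c)=L^{-\infty}$. On $\Omega$ we have, for every $x\in Q_0$,
\[
w_x\le w_{y_{Q_k}}+\sum_iD_{Q_i}.
\]
Since all $w_y$ are non-negative, property (a) gives
\[
\sE\big[\one_\Omega\,w_{y_{Q_k}}\big]\le c^{-1}\sE\sum_{y\in Q_k}R_yw_y=c^{-1}\rho^d\,\Gamma(\chi_{Q_k},f).
\]
Large values of $R_x$ are negligible. Indeed, the substitution $S\to S-x$ and \eqref{flip} show that
\[
\sE\big[R_x^2\one_{R_x>M}\big]=\sP\big(x\in S,\ \psi(S-x)<\psi(S)/M\big)=L^{-\infty}.
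\]
By \eqref{wpos},
\[
R_xw_x\le M\one_\Omega w_x+\big(M\one_{\Omega^c}+R_x\one_{R_x>M}\big)F,
\]
and the last term has expectation $L^{-\infty}$. Combining these estimates,
\[
\Gamma(\chi_{Q_0},f)\le L^{o(1)}\Big(\Gamma(\chi_{Q_k},f)+\sum_{Q\in\gamma}\sE D_Q\Big)+L^{-\infty}.
\]
Average over $\gamma$, and use the Cauchy-Schwarz inequality, \eqref{DQ} and \eqref{Gam}. As $\sqrt J\|f\|_2\ge\|f\|_2^2\ge L^{-2d}$, we obtain
\[
\sigma(f)^2\le L^{o(1)}\big(\sigma(f')\sigma(f)+\sqrt J\,\|f\|_2\big),
\]
which implies \eqref{tr}.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The continuity argument}

Put $\alpha=1/(8d)$ and $\delta=\alpha/d$. Given $L$, let $\ell$ and $L'$ be the smallest powers of $2$ not less than $L^{1-\alpha}$ and $L^{1+\delta}$ respectively. Let $L_*$ be a power of $2$ so large that all the estimates below hold for $L\ge L_*$. None of their constants depends on $L_*$ or $s$. Define
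\[
L_{\max}=\max\{L':\ \rho(L)<L_*\},\qquad s=L_{\max}^{-2}.
\]

For an $L$-cube $B$, call a set $G\subset B$ \textit{full} if it is a union of $\rho(L)$-cubes and $|G|\ge\frac{199}{200}|B|$. Put
\[
\mathcal A(h)=\max_{L_*\le L\le N}\ \max_{B}\ \min_{G\text{ full}}\ L^{3/2}\sigma(\chi_G)^2 .
\]
This is a continuous function of $h>0$.

\begin{proposition}\label{boot}
Let $64N^{-2}\le h\le L_*^{-2}$. If $\mathcal A(h)\le2$, then $\mathcal A(h)\le1$. Moreover, $\mathcal A(L_*^{-2})\le1$.
\end{proposition}

\begin{proof}
Let $B$ be an $L$-cube with $L\ge L_*$, and let $\rho=\rho(L)$. If $h\ge(L')^{-2}$, then \eqref{field} gives
\begin{equation}\label{easy}
\sigma(\chi_B)^2\le CL^{1+\delta-d}\le L^{-3/2}.
\end{equation}
This proves the last assertion.

Assume now that $h<(L')^{-2}$, so that $L'\le N/8$, and that $\mathcal A(h)\le2$. Let $B'$ be the $L'$-cube containing $B$. It has a full subset $G'$ with
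\[
\sigma(\chi_{G'})^2\le2(L')^{-3/2}.
\]
Note that $G'$ is a union of $\rho$-cubes.

Choose independently a uniform $\rho$-cube in $B$, the \textit{origin}, and a uniform $\rho$-cube in $B'$, the \textit{target}. Join them by the path $\gamma$ of $\rho$-cubes which adjusts the coordinates one after another. It has at most $dL'/\rho$ cubes. On each of its $d$ segments the $d-1$ constant coordinates are independent and uniform on intervals of length at least $L$. Hence
\begin{equation}\label{hit}
\pi(\gamma\text{ meets a given $r$-cube})\le d\,(r/L)^{d-1},\qquad\rho\le r\le L .
\end{equation}
Call $\gamma$ \textit{useful} if its target lies in $G'$ and all its cubes are anchored. In Sections 6.2 and 6.3 we prove:
\begin{quote}
$(*)$ For at least $199/200$ of the origins, the conditional probability that $\gamma$ is useful is at least $1/2$.
\end{quote}
Let $G$ be the union of these origins. It is a full subset of $B$. Choose the origin uniformly in $G$ and then condition $\gamma$ to be useful. The new law is at most $3\pi$. So in Proposition \ref{transport} we have $f=\chi_G$, $f'\le3\chi_{G'}$ and, by \eqref{hit},
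\begin{equation}\label{J}
J\le C(\rho/L)^{d-1}L'/\rho=L^{2-d+\delta+o(1)}.
\end{equation}
Using \eqref{mono}, we conclude that
\[
\sigma(\chi_G)^2\le L^{o(1)}\big(L^{-3(1+\delta)/2}+L^{1-d+\delta/2}\big)\le L^{-3/2}. \qedhere
\]
\end{proof}

\subsection{Proof of $(*)$ at large scales: $\rho\ge L_*$}

The hypothesis $\mathcal A(h)\le2$ and Lemma \ref{ampl} give $m(\chi_Q)\ge1/8$ for every $L_*$-cube $Q$. The same bound follows for every larger dyadic cube. A $\rho$-cube $Q$ has a full subset $G_Q$ with $\sigma(\chi_{G_Q})^2\le2\rho^{-3/2}$, and $m(\chi_{G_Q})\ge1/8-1/200\ge1/10$. So every $\rho$-cube is anchored. The path is then useful as soon as its target lies in $G'$, and $(*)$ follows.

\subsection{Proof of $(*)$ at small scales: $\rho<L_*$}

Here the hypothesis says nothing about $\rho$-cubes. However, $L'\le L_{\max}$, so $B'$ satisfies \eqref{range}. We use the rough cubes of $B'$. Call $\gamma$ \textit{smooth} if it meets no rough cube of side between $\rho$ and $\ell$. By Lemma \ref{rough} and \eqref{hit},
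\begin{equation}\label{smooth}
\pi(\gamma\text{ is not smooth})\le L^{o(1)}\sum_{r\le\ell}\Big(\frac{L'}r\Big)^{d-2}\Big(\frac rL\Big)^{d-1}\le L^{(d-2)\delta-\alpha+o(1)}=o(1),
\end{equation}
where the sum is over powers of $2$.

Group the paths into \textit{bundles}, according to the $\ell$-cubes containing their origin and their target. All paths of a bundle traverse the same sequence of $\ell$-cubes. We label these $A_0,\dots,A_n$, starting from the target. Call the bundle \textit{admissible} if at least $3/4$ of $A_0$ lies in $G'$ and at least $3/4$ of its paths are smooth. Then at least half of its paths are smooth and end in $G'$. We call these its \textit{good} paths.

\textit{We show that every good path of an admissible bundle is useful.} Put $\omega=3C_0/\rho$. By \eqref{tele}, every $\rho$-cube $Q\subset A_j$ on a good path satisfies
\begin{equation}\label{near}
\sigma(\chi_Q-\chi_{A_j})\le\omega .
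\end{equation}
Since the $A_j$ are not rough, we also have $\sigma(\chi_{A_j}-\chi_{A_{j-1}})\le\omega$.

Take a uniformly distributed good path, and let $f'$ be the average of $\chi_Q$ over its target $Q$. Then $f'\le2(L'/\ell)^d\chi_{G'}$. Since $2d(\alpha+\delta)\le1/3$, monotonicity \eqref{mono} gives $\sigma(f')^2\le L^{-1}$.

We prove by induction that $\sigma(\chi_{A_j})\le2\omega$ for all $j$. For $j=0$ this follows from \eqref{near} and $\sigma(f')\le\omega$. Suppose that it holds for all indices below $j$. Then $\sigma(\chi_{A_j})\le3\omega$. By \eqref{near}, every cube $Q$ of a good path in $A_0\cup\dots\cup A_j$ satisfies
\[
\sigma(\chi_Q)^2\le16\omega^2\le\rho^{-3/2}.
\]
Lemma \ref{ampl}, applied at the scale $\rho$, shows that all these cubes are anchored. We may therefore apply Proposition \ref{transport} to the portion of the random good path between its last cube in $A_j$ and its target. As in \eqref{hit}, a given $\rho$-cube is visited with probability at most $2d(\rho/\ell)^{d-1}$. Hence
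\[
J\le C(\rho/\ell)^{d-1}L'/\rho\le L^{-7/8+o(1)},\qquad \sigma(f)^2\le L^{o(1)}\big(\sigma(f')^2+J\big)\le L^{-1/2}.
\]
Here $f$ is an average of vectors $\chi_Q$ satisfying \eqref{near}. Thus $\sigma(\chi_{A_j})\le\omega+L^{-1/4}\le2\omega$, which completes the induction. In its course we have shown that all cubes of all good paths are anchored.

It remains to estimate the probability that $\gamma$ is not a good path of an admissible bundle. This can happen in two ways.
\begin{itemize}
\item The target lies outside $G'$, or in an $\ell$-cube of which less than $3/4$ belongs to $G'$. This has probability at most $5/200$, whatever the origin.
\item The path is not smooth, or more than a quarter of the paths in its bundle are not smooth. By \eqref{smooth} this has probability $o(1)$.
\end{itemize}
Markov's inequality now gives $(*)$. \hfill$\square$

\subsection{Completion of the proof}

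By Proposition \ref{boot} and continuity, $\mathcal A(h)\le1$ for all $h\in[64N^{-2},L_*^{-2}]$. As in Section 6.2, every dyadic cube of side at least $L_*$ has $m(\chi_B)\ge1/8$. This is (i). The bound on the zero-mode density follows from \eqref{ray}.

We also know that all $\rho(L)$-cubes are anchored whenever $\rho(L)\ge L_*$. Fix such an $L$, depending only on $d$, for which the probability in \eqref{Omega} is at most $1/2$. If $N\ge L$, then \eqref{flip} gives $m_x=\sE[X_x\psi/\psi]\ge1/(2M)$ for every $x$. If $N<L$, the parameters range over a compact set on which $m_x>0$. Together with \eqref{ray} this proves (ii).

By \eqref{ray} and \eqref{Gam}, the quantity in (iii) lies between $0$ and $\sigma(\chi_B)^2$. Let now $\delta\in(0,1/2)$ be arbitrary, and define $L'$ accordingly. We show that $\sigma(\chi_B)^2\le L^{1-d+2\delta}$ for all $L\ge L(d,\delta)$, by downward induction on $L$. If $h\ge(L')^{-2}$, this follows from the first inequality of \eqref{easy}. Otherwise apply Proposition \ref{transport} to the unconditioned path from $B$ to $B'$, all of whose cubes are anchored. By \eqref{J} and the induction hypothesis,
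\[
\sigma(\chi_B)^2\le L^{o(1)}\big(L^{(1+\delta)(1-d+2\delta)}+L^{1-d+\delta/2}\big)\le L^{1-d+2\delta}.
\]
The finitely many smaller scales are absorbed in $C_\epsilon$. This proves (iii), and hence Theorem \ref{main}. \hfill$\square$

\section{Phase Diagram}

\subsection{Ergodic random potential}

Let $t_{xy}=1$ and $v_x=\varepsilon_x^\omega-\mu$, where $\{\varepsilon_x^\omega\}_{x\in\mathbb Z^d}$ is a bounded, stationary and ergodic random field. We identify $\Lambda$ with a cube centred at the origin. By the usual decomposition into blocks and the ergodic theorem, $E(H)/|\Lambda|$ converges almost surely to a non-random function $e(\mu,h)$, which is concave in $h$. The order parameter is the quasi-average
\[
r(\mu)=\lim_{h\downarrow0}\frac{e(\mu,0)-e(\mu,h)}{2h}.
\]
It plays the role of the parameter $r$ in \cite{DPZ}.

\begin{corollary}\label{weak}
Let $d\ge3$ and suppose that $|\varepsilon_x^\omega-\mu|\le s$ almost surely. Then $r(\mu)\ge1/16$. Moreover, for almost every $\omega$ the infinite system without source has a ground state with off-diagonal long-range order: $\langle a_x^*a_y\rangle\ge c_*^2$ for all $x,y\in\mathbb Z^d$.
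\end{corollary}

\begin{proof}
By Theorem \ref{main}(i), $-\partial_hE(H)\ge|\Lambda|/8$ on $[64N^{-2},L_*^{-2}]$. Integrate and let $N\to\infty$ to get the first claim. For the second, take a weak limit point of the states $\langle\cdot\rangle$ as $N\to\infty$ and $h=64N^{-2}$. It is a ground state of the limiting interaction, and it inherits (ii).
\end{proof}

\subsection{Bernoulli random potential}

Let the $\varepsilon_x^\omega$ be independent, equal to $\varepsilon$ with probability $p$ and to $0$ otherwise. Take $\mu=\varepsilon/2$. For $p=1/2$, particle-hole symmetry shows that the mean density is exactly $1/2$ for all $\varepsilon$.

\begin{corollary}
Let $d\ge3$. Then $r(\varepsilon/2)\ge1/16$ if $0\le\varepsilon\le2s$, and $r(\varepsilon/2)=0$ if $\varepsilon>4d$.
\end{corollary}

\begin{proof}
The first statement is Corollary \ref{weak}. The second is elementary; for a staggered potential compare \cite[Theorem 2]{ALSSY}. The identity $\langle[H,a_x]\rangle=0$ reads
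\[
v_x\langle a_x\rangle=\Big\langle(1-2n_x)\Big(h+\sum_{y\sim x}a_y\Big)\Big\rangle .
\]
Since $\psi>0$, we have $|\langle(1-2n_x)a_y\rangle|\le\langle a_y\rangle$. As $|v_x|=\varepsilon/2$, it follows that $(\varepsilon/2-2d)\max_x\langle a_x\rangle\le h$.
\end{proof}

In \cite{DPZ} the total hopping rate is $1$, and the critical amplitude at half filling is $2$. Our total rate is $2d$, so that value corresponds exactly to $4d$. Thus the transition found for infinite-range hopping also occurs for nearest-neighbour hopping, and the mean-field threshold is an upper bound for it.

\section{Conclusion}

We have shown that the condensate of the half-filled hard-core lattice gas in $d\ge3$ is stable under all small perturbations of the potential and of the hopping amplitudes. Reflection positivity is used only on an auxiliary clean torus of bounded size. The Lee-Yang theorem carries its consequences into the disordered system, and positivity of the ground state carries them to arbitrarily large scales.

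Several questions remain open. The admissible disorder strength $s$ given by the proof is very small. Condensation is obtained in the sense of quasi-averages, and we have not proved long-range order for the finite-volume ground state at $h=0$. We also do not treat finite on-site repulsion, positive temperature, dimension two, or densities far from $1/2$. Finite repulsion would require a version of Lemma \ref{harnack} that is uniform near multiply occupied sites. Positive temperature would require a substitute for the Dirichlet form bound \eqref{Dir}.

\begin{thebibliography}{WBGL}

\bibitem[A]{A} T. Asano, Theorems on the partition functions of the Heisenberg ferromagnets, \textit{J. Phys. Soc. Japan} \textbf{29}: 350--359 (1970).

\bibitem[A-Y]{ALSSY} M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, Bose-Einstein quantum phase transition in an optical lattice model, \textit{Phys. Rev.} A \textbf{70}: 023612 (2004).

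\bibitem[BB]{BB} J. Borcea and P. Br\"and\'en, The Lee-Yang and P\'olya-Schur programs. I. Linear operators preserving stability, \textit{Invent. Math.} \textbf{177}: 541--569 (2009).

\bibitem[BD]{BD} J.-B. Bru and T. C. Dorlas, Exact solution of the infinite-range-hopping Bose-Hubbard model, \textit{J. Stat. Phys.} \textbf{113}: 177--195 (2003).

\bibitem[B-S]{BKPS} C. Boccato, J. Kerner, M. Pechmann and W. Spitzer, Existence and absence of Bose-Einstein condensation in the interacting random Kac-Luttinger model, arXiv:2606.30277 (2026).

\bibitem[C-W]{COSW} Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner, Homogeneous multivariate polynomials with the half-plane property, \textit{Adv. Appl. Math.} \textbf{32}: 88--187 (2004).

\bibitem[DLS]{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, \textit{J. Stat. Phys.} \textbf{18}: 335--383 (1978).

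\bibitem[DPZ]{DPZ} T. C. Dorlas, L. A. Pastur and V. A. Zagrebnov, Condensation in a disordered infinite-range hopping Bose-Hubbard model, arXiv:math-ph/0603047 (2006).

\bibitem[F-F]{FWGF} M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Boson localization and the superfluid-insulator transition, \textit{Phys. Rev.} B \textbf{40}: 546--570 (1989).

\bibitem[K]{K} G. Knese, Global bounds on stable polynomials, arXiv:1708.01699 (2017).

\bibitem[KLS]{KLS} T. Kennedy, E. H. Lieb and B. S. Shastry, The XY model has long-range order for all spins and all dimensions greater than one, \textit{Phys. Rev. Lett.} \textbf{61}: 2582--2584 (1988).

\bibitem[LPZ]{LPZ} O. Lenoble, L. A. Pastur and V. A. Zagrebnov, Bose-Einstein condensation in random potentials, \textit{C. R. Physique} \textbf{5}: 129--142 (2004).

\bibitem[MHL]{MHL} M. Ma, B. I. Halperin and P. A. Lee, Strongly disordered superfluids: quantum fluctuations and critical behavior, \textit{Phys. Rev.} B \textbf{34}: 3136--3143 (1986).

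\bibitem[O1]{O1} OpenAI, Ground-state condensation in the dilute hard-sphere gas, preprint, github.com/openai/math (2026).

\bibitem[O2]{O2} OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet, preprint, github.com/openai/math (2026).

\bibitem[RT]{RT} C. Rayudu and J. Takahashi, Spectral gap of Lee-Yang Hamiltonians, arXiv:2607.10765 (2026).

\bibitem[SF]{SF} M. Suzuki and M. E. Fisher, Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models, \textit{J. Math. Phys.} \textbf{12}: 235--246 (1971).

\bibitem[SW]{SW} R. Seiringer and S. Warzel, Decay of correlations and absence of superfluidity in the disordered Tonks-Girardeau gas, \textit{New J. Phys.} \textbf{18}: 035002 (2016).

\bibitem[W]{W} D. G. Wagner, Multivariate stable polynomials: theory and applications, \textit{Bull. Amer. Math. Soc.} \textbf{48}: 53--84 (2011).

\bibitem[W-L]{WBGL} B. Wong, S. Bravyi, D. Gosset and Y. Liu, Lee-Yang tensors and Hamiltonian complexity, arXiv:2602.03605 (2026).

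\end{thebibliography}
\end{document}
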